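\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pf}{\medskip\noindent{\bf Proof.}\ \ }
\newcommand{\epf}{\hfill$\triangleleft$\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[Master functions and Selberg integrals]
{Master functions, tensor product multiplicities, and Selberg integrals for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\la,\mu,\nu$ be dominant integral weights of a simple Lie algebra.
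Integrals of the master function identify the multiplicity space of $L_\nu$ in
$L_\la\otimes L_\mu$ with its quantum counterpart. We show that the determinant of this
identification is, up to a rational function of the quantum parameter, an explicit
product of gamma functions whose exponents are tensor product multiplicities.
For every triple of multiplicity one this gives an integral of Selberg type.
It proves the conjecture of Mukhin and Varchenko on such integrals, with the domain of
integration understood as a chain. The integral of the master function without a weight
function is our product times a rational function of the exponent. We find that
rational function when one of the modules is a Verma module.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Master functions and multiplicities}

Let $\g$ be a complex simple Lie algebra with simple roots $\al_1,\dots,\al_r$, positive roots
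$\Delta$, Weyl group $W$ and sign character $\epsilon$. Normalize the scalar product so that
$d_\al=(\al,\al)/2$ equals $1$ for short roots. Write $d_i=d_{\al_i}$,
$\la_i=(\la,\al_i)/d_i$ and $w\cdot\la=w(\la+\rho)-\rho$. Let $P$ be Kostant's partition
function, extended by zero, and put
\begin{equation}\label{N}
N(\la,\mu,\nu)=\sum_{w,w'\in W}\epsilon(ww')\,P(w\cdot\la+w'\cdot\mu-\nu)\,.
\end{equation}
For dominant integral weights this is the multiplicity of the irreducible module $L_\nu$ in
$L_\la\otimes L_\mu$. It is skew-invariant under the shifted action of $W$ on each argument, so for
other integral weights it is zero or a multiplicity with a sign.

Fix dominant integral $\la,\mu,\nu$ such that
$$
\beta=\la+\mu-\nu=k_1\al_1+\dots+k_r\al_r\,,\qquad k_i\in\Z_{\geq0}\,,\qquad k=k_1+\dots+k_r>0\,.
$$
A {\it word} of weight $\beta$ is a sequence $u=(u_1,\dots,u_k)$ in which $i$ occurs $k_i$ times.
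Its {\it master function} is
$$
\Phi_u(t)=\prod_{p=1}^k t_p^{-(\la,\al_{u_p})}(1-t_p)^{-(\mu,\al_{u_p})}
\prod_{p<p'}(t_{p'}-t_p)^{(\al_{u_p},\al_{u_{p'}})}\,.
$$
Up to sign and numbering of variables it does not depend on $u$. Let
$\DD=\{0<t_1<\dots<t_k<1\}$. Let $\LL$ be a product of $k$ vertical lines, oriented upwards,
with $0<\re t_1<\dots<\re t_k<1$. On $\DD$ and $\LL$ the numbers $t_p$, $1-t_p$, $t_{p'}-t_p$ have
positive real parts, and we define $\Phi_u^s$ by principal branches.

Let $F$ be the free associative algebra on $f_1,\dots,f_r$. We identify $u$ with
$f_{u_1}\cdots f_{u_k}$, so that words form a basis of the weight space $F_\beta$.
Let $K_q\subset F$ be the ideal generated by the quantum Serre elements, written with symmetric
binomial coefficients in $q^{d_i}$. Thus $U=F/K_1$ is $U(\n_-)$, and $U_q=F/K_q$ is its
quantization. Set
\begin{equation}\label{M}
M_q=\Big(U_q\Big/\Big(\sum_i f_i^{\la_i+1}U_q+\sum_i U_qf_i^{\mu_i+1}\Big)\Big)_\beta\,,
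\qquad M=M_1\,.
\end{equation}
The map $u\mapsto v_\la\otimes uv_\mu$ identifies $M$ with the space of $\n_-$-coinvariants of weight
$\nu$ in $L_\la\otimes L_\mu$. Hence $\dim M=N(\la,\mu,\nu)$. Introduce
$$
\omega_u(t)=\sum_{\sigma\in S_k}
\frac{f_{u_{\sigma_1}}\cdots f_{u_{\sigma_k}}}
{t_{\sigma_1}(t_{\sigma_2}-t_{\sigma_1})\cdots(t_{\sigma_k}-t_{\sigma_{k-1}})(1-t_{\sigma_k})}\,.
$$
Its image in $M$ is, up to sign, that of the weight function from the hypergeometric solutions of
the KZ equations \cite{SV}. Define a linear map $\Xi:F_\beta\to F_\beta$ by
$$
\Xi(u)=\frac1{(2\pi\ii)^k}\int_\LL\Phi_u(t)^{-s}\,\omega_u(t)\,dt_1\cdots dt_k\,.
$$
The integral converges absolutely for small $s$. Throughout the paper
$$
q=e^{\pi\ii s}\,,\qquad G(x)=\Gamma(1-sx)\,,\qquad x_{\al,j}(\la)=(\la+\rho,\al)-jd_\al\,.
$$

Consider the finite product
\begin{multline}\label{Pi}
\Pi=\prod_{i=1}^rG(d_i)^{k_iN(\la,\mu,\nu)}\,
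\prod_{\al\in\Delta}\Bigg\{
{\prod_j}'\,G\big(x_{\al,j}(\la)\big)^{N(\la-j\al,\mu,\nu)}\\
\times{\prod_j}'\,G\big(x_{\al,j}(\mu)\big)^{N(\la,\mu-j\al,\nu)}\,
\prod_{j\geq1}\bigg(\frac{G(jd_\al)}{G(x_{\al,-j}(\nu))}\bigg)^{N(\la,\mu,\nu+j\al)}\Bigg\}\,.
\end{multline}
A primed product runs over those $j\geq1$ for which the argument of $G$ is positive.

\begin{thm}\label{T1}
For $s$ near zero, $\Xi$ induces an isomorphism $M_q\to M$. Words which form a basis of $M$ also
form a basis of $M_q$, and in these bases
$$
\det\big(\Xi:M_q\to M\big)=R(q)\,/\,\Pi\,,\qquad R\in\Q(q),\quad R(1)=1\,.
$$
\end{thm}

\noindent{\bf Remark.}\ A change of basis of $M_q$ over $\Q(q)$ can absorb $R$.
The proof expresses $R$ through quantum integers and determinants of finite complexes. We do not
give a closed formula for it.

\medskip\noindent{\bf Example.}\ Let $\g=sl_2$, and let $\la=l$, $\mu=m$ with $k\leq l,m$. Then
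$$
\Pi=\prod_{j=1}^k\frac{G(1)\,G(l+1-j)\,G(m+1-j)}{G(j)\,G(l+m-k+2-j)}\,.
$$
Up to elementary factors this is the value of Selberg's integral \cite{Se}.
Scherbak and Varchenko \cite{ScV} showed that $sl_2$ multiplicities count orbits of critical
points of the master function. In this example there is one orbit, and it consists of the saddle
points of the integrand.

\medskip
Determinants of hypergeometric integrals for arrangements with generic exponents were found in
\cite{V1,DT}. General results on the gamma factors of such determinants are in \cite{LS}. For the
product of a Verma module and an $sl_N$ module see \cite{MaV}. The exponents in
Theorem \ref{T1} are resonant, both at $0,1$ and on the diagonals, and $M$ is only a subquotient
of the cohomology of the arrangement. The primed products have the shape of Jantzen's formula
\cite{J}, with gamma functions in place of integers.

\subsection{Multiplicity one and Selberg integrals}

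Mukhin and Varchenko \cite{MV} conjectured that, whenever the multiplicity is one, a power of the
master function can be integrated over a suitable real domain to give a product of gamma
functions. The conjecture specifies neither the domain nor the product; see the survey \cite{FW}.
As in \cite{TV,W}, we allow the domain to be a linear combination of chambers. The chambers
in $(0,1)^k$, up to symmetry, are the pairs $(u,\DD)$.

\begin{thm}\label{T2}
Let $N(\la,\mu,\nu)=1$, and let $T$ be a nonzero functional on $M$ with rational values on words.
There is a functional $T_q$ on $M_q$, whose values $T_q(u)$ lie in $\Q(q)$ and equal $T(u)$ at
$q=1$, such that the following holds for $s$ near zero.
\begin{itemize}
\item For every word $u$,
\begin{equation}\label{S1}
\frac1{(2\pi\ii)^k}\int_\LL\Phi_u^{-s}\;T(\omega_u)\,dt=\frac{T_q(u)}{\Pi}\,.
\end{equation}
\item There is $\varrho\in\Q(s)$, regular and nonzero at $s=0$, such that
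\begin{equation}\label{S2}
\sum_uT_q(u)\int_\DD\Phi_u^s\,dt=\varrho(s)\;\Pi\,.
\end{equation}
\end{itemize}
\end{thm}

The relations (\ref{M}) determine the coefficients $T_q(u)$ up to a common factor.
Since $s-a=\Gamma(s-a+1)/\Gamma(s-a)$, we obtain the conjecture in the following form.

\medskip\noindent{\bf Corollary of Theorem \ref{T2}.}\ {\it For every simple Lie algebra and every
triple of multiplicity one, the integral of $\Phi^s$ over the chain $\sum_uT_q(u)\,(u,\DD)$ is a
nonzero constant times a product of integer powers of gamma functions of linear functions of $s$.}

\medskip\noindent{\bf Remark.}\ A finer form of the conjecture asks that all arguments be linear
in the weights. This is true in (\ref{S1}). In (\ref{S2}) we prove it under the assumptions of
Theorem \ref{T4} below. For a general triple we do not determine $\varrho$.

\medskip\noindent{\bf Example.}\ Let $\g=G_2$, with $\al_1$ short, and let $L_\la=L_\mu=L_\nu$ be the
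module of dimension $7$. Then $\beta=2\al_1+\al_2$, and $(1,2,1)$ is the only word which is
nonzero in $M_q$. Formula (\ref{Pi}) gives $\Pi=G(1)^2G(2)G(4)/G(8)$. This can be checked directly.
Integrating over $t_2$, and then applying Selberg's formula and the duplication formula, one finds
$$
\int_\DD\Phi_{(1,2,1)}^s\,dt=\frac{\Gamma(1-s)^2\,\Gamma(1-2s)\,\Gamma(2-4s)}{(1-3s)\,\Gamma(4-8s)}\,.
$$

\subsection{Selberg integrals and Verma modules}\label{gen}

Let $I,J\subset\{1,\dots,r\}$, with Weyl groups $W_I,W_J$ and sets of positive roots
$\Delta_I,\Delta_J$. We now require only that $\la_i\in\Z_{\geq0}$ for $i\in I$, that
$\mu_i\in\Z_{\geq0}$ for $i\in J$, and that $\nu_i\geq0$ for $i\in I\cap J$. The other coordinates of
$\la,\mu$ are arbitrary complex numbers, which we call {\it free}. This amounts to replacing
$L_\la,L_\mu$ by generalized Verma modules. The definitions change as follows.
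\begin{itemize}
\item In (\ref{N}) we sum over $W_I\times W_J$. In (\ref{M}) the first sum is over $I$ and the second
over $J$.
\item In (\ref{Pi}) the first primed product runs over all $j\geq1$ if $\al\notin\Delta_I$, and the
second runs over all $j\geq1$ if $\al\notin\Delta_J$.
\item In (\ref{Pi}) the numerator $G(jd_\al)$ is replaced by $G(jd_\al)^{\iota(\al)-1}$, where
$\iota(\al)$ is the number of the sets $\Delta_I,\Delta_J$ which contain $\al$.
\end{itemize}

\begin{thm}\label{T3}
Theorems \ref{T1} and \ref{T2} hold for all $I,J$, with $\varrho\in\C(s)$. The functions $R$ and
$T_q(u)$ do not depend on the free coordinates.
\end{thm}

If $I=\emptyset$, the first module is a Verma module, and $N(\la,\mu,\nu)$ is a weight
multiplicity of the second. Denote by $\Pi^+$ the product obtained from $\Pi$ by adding the height
$\hgt\al$ to the arguments of all factors $\Gamma(1-sx_{\al,j}(\la))$ and
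$\Gamma(1-sx_{\al,-j}(\nu))$.

\begin{thm}\label{T4}
Let $I=\emptyset$ and $N(\la,\mu,\nu)=1$. Let $\mathcal R$ be the set of pairs
$(\al,j)\in\Delta\times\Z_{>0}$ with $N(\la,\mu,\nu+j\al)\neq0$. Then $\mathcal R$ has $k$ elements, and
$$
\sum_uT_q(u)\int_\DD\Phi_u^s\,dt=C\;\Pi^+\prod_{(\al,j)\in\mathcal R}\frac1{\hgt\al-sx_{\al,j}(\la)}\,,
$$
where $C$ is a nonzero rational number independent of $s$ and of the free coordinates.
\end{thm}

The cases of the conjecture known to us are $sl_2$ \cite{Se}, the $sl_3$ family of \cite{TV},
Warnaar's family for $sl_{n+1}$ \cite{W}, and the vector representations of types $B,C,D$
\cite{MT}. In each of them one weight is generic and the other module has one-dimensional weight
spaces. They satisfy the assumptions of Theorem \ref{T4}, after $t\mapsto1-t$ if necessary.

\medskip
The proof has three steps. In Sec.~\ref{arb} we show that $\Xi$ relates the classical and quantum
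contravariant forms. In Sec.~\ref{res} this gives the zeros of the determinant for two Verma
modules, and hence the determinant up to a function of $\la+\mu$. In Sec.~\ref{BGG} that function
is found from the resolution of the trivial module, and a second use of the
Bernstein--Gelfand--Gelfand resolution gives the general formula. This last step is a multiplicative
analogue of the inclusion-exclusion count in \cite{ScV}.

\section{Integrals with arbitrary exponents}\label{arb}

The material of this section is known in substance. The matrix $\Theta$ below is of the kind studied
in \cite{Te}, and the dualities are those of \cite{Mi,BD}. That hypergeometric integrals relate the
two contravariant forms is due to Varchenko \cite{V2}. We derive the precise statements that
we need.

\subsection{Two matrices}

Let $e=(a,c,b)$ be a collection of complex numbers $a_p$, $c_p$, $b_{pp'}=b_{p'p}$, where
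$p,p'\in\{1,\dots,k\}$ and $p\neq p'$. For a nonempty set $E\subset\{1,\dots,k\}$ put
$$
b(E)=\sum_{p<p',\ p,p'\in E}b_{pp'}\,,\qquad a(E)=\sum_{p\in E}a_p+b(E)\,,\qquad
c(E)=\sum_{p\in E}c_p+b(E)\,.
$$
Let $V$ be the vector space whose basis is the set of orderings $\sigma=(\sigma_1,\dots,\sigma_k)$ of
$\{1,\dots,k\}$. Write $p'<_\sigma p$ if $p'$ precedes $p$ in $\sigma$. Define $\DD_\sigma,\LL_\sigma$ as
$\DD,\LL$ with the variables taken in the order $\sigma$. Put
\begin{gather*}
\Psi_\sigma=\prod_pt_p^{a_p}(1-t_p)^{c_p}\prod_{p'<_\sigma p}(t_p-t_{p'})^{b_{pp'}},\qquad
A_\sigma=\prod_p\Big(\frac{a_p}{t_p}+\sum_{p'<_\sigma p}\frac{b_{pp'}}{t_p-t_{p'}}\Big),\\
\phi_\sigma=\frac1{t_{\sigma_1}(t_{\sigma_2}-t_{\sigma_1})\cdots(t_{\sigma_k}-t_{\sigma_{k-1}})}\,,\qquad
\psi_\sigma=\frac{\phi_\sigma}{1-t_{\sigma_k}}\,.
\end{gather*}
Define operators on $V$ by
$$
\Xi\,\sigma=\sum_\tau\Big(\frac1{(2\pi\ii)^k}\int_{\LL_\sigma}\Psi_\sigma^{-1}\psi_\tau\,dt\Big)\tau\,,\qquad
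\Theta\,\tau=\sum_\sigma\Big(\int_{\DD_\sigma}\Psi_\sigma A_\tau\,dt\Big)\sigma\,.
$$

The complement $X$ of the hyperplanes $t_p=0$, $t_p=1$, $t_p=t_{p'}$ is the moduli space
$M_{0,k+3}$. The forms $A_\tau dt$ and $\psi_\tau dt$ are logarithmic on its Deligne--Mumford
compactification. The closure of $\DD_\sigma$ there is a manifold with corners, and the orders of
$\Psi_\sigma$ along its faces are among $a(E)$, $c(E)$, and $b(E)$ with $|E|>1$. So $\Theta$ converges when
all exponents are positive. It continues meromorphically to all $e$, with poles only where one of
these orders lies in $\Z_{\leq0}$.

Let $\Omega$ be the convex domain
$$
\re(a_p+c_p)>-\frac1k+\sum_{p'\neq p}\max(0,-\re b_{pp'})\,,\qquad p=1,\dots,k\,.
$$

\begin{lemma}\label{conv}
The integrals defining $\Xi$ converge absolutely and are holomorphic in $\Omega$. They are entire
functions of exponential type on each line $(a+x\xi,\,c-x\xi,\,b)$, $x\in\C$, in $\Omega$. At $e=0$ we
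have $\Xi=1$.
\end{lemma}

\pf Let $y_p=\operatorname{Im}t_p$ and $\langle y\rangle=1+|y|$. The lines are disjoint, and
$\langle y_p-y_{p'}\rangle\leq\langle y_p\rangle\langle y_{p'}\rangle$. Hence
$|\Psi_\sigma^{-1}|\leq C\max_p\langle y_p\rangle^\eta$ with $0\leq\eta<1$, locally uniformly in $\Omega$.
Also $|\psi_\tau|\leq C\prod_{j=0}^k\langle z_j\rangle^{-1}$, where $z_0,\dots,z_k$ are the increments of
the sequence $0,y_{\tau_1},\dots,y_{\tau_k},0$. In the region where a given increment is the largest,
take the other $k$ as coordinates. The integrand is then at most
$C\prod\langle z_j\rangle^{-1-(1-\eta)/k}$, which is integrable.

The second claim holds because $\log(t_p/(1-t_p))$ is bounded on the lines. For $e=0$, close the
contours to the left, starting with $t_{\sigma_1}$. The first integral picks up only the pole
$t_{\sigma_1}=0$, which is present only if $\tau_1=\sigma_1$. Continue by induction.\epf

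Let $\Omega^\circ\subset\Omega$ be the set where none of $a(E),c(E),b(E)$ is a negative integer.

\begin{proposition}\label{inv}
We have $\Xi\,\Theta=1$. On $\Omega^\circ$ both matrices are holomorphic and invertible.
\end{proposition}

\pf We use the twisted period relation \cite{CM,Mat}; for $M_{0,k+3}$ see \cite{BD,Mi}. For generic $e$
the twisted homology and cohomology of $X$ are concentrated in degree $k$ and have dimension $k!$,
and ordinary homology coincides with locally finite homology. Let $\gamma_\sigma,\gamma'_\sigma$ be bases of
cycles for $\Psi,\Psi^{-1}$ which are dual under the intersection pairing. The relation says that for
logarithmic $k$-forms $\eta,\eta'$,
$$
\sum_\sigma\int_{\gamma_\sigma}\Psi\eta\int_{\gamma'_\sigma}\Psi^{-1}\eta'
=\pm(2\pi\ii)^k\sum_x\frac{\operatorname{Res}_x\eta\;\operatorname{Res}_x\eta'}{n_1(x)\cdots n_k(x)}\,.
$$
Here $x$ runs over the points where $k$ boundary divisors meet, and $n_j(x)$ are the orders of $\Psi$
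along these divisors.

The cycle $\LL_\sigma$ meets $\DD_\sigma$ transversally at one point and misses the other chambers. So
these cycles form dual bases, up to a common sign. Their periods are given by our integrals: this
is clear when the integrands vanish to high order at the boundary, and follows in general by analytic
continuation. As $A_\tau$ is homogeneous of degree $k$ in $e$, the matrix $\Xi\Theta$ is a rational
function of $e$, homogeneous of degree zero. By Lemma \ref{conv} it remains to show that
$\Theta(\delta e)\to1$ as $\delta\to+0$, when $a,b>0$ and $c\geq0$.

Number the variables so that $\tau=(1,\dots,k)$, and let
$\Psi^{(p)}=t_p^{\delta a_p}\prod_{p'<p}|t_p-t_{p'}|^{\delta b_{pp'}}$. The integrand in $\Theta\tau$ is
$\prod_p(1-t_p)^{\delta c_p}$ times the signed measure
$$
dm=\prod_p\frac{\partial\Psi^{(p)}}{\partial t_p}\,dt_p\,.
$$
As a function of $t_p\in(0,1)$, the factor $\Psi^{(p)}$ takes values in $[0,1]$ and has at most $2k$
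intervals of monotonicity. Hence $m$ has bounded total variation. If $t_{p'}\leq p'/2k$ for all
$p'<p$, the variation of $\Psi^{(p)}$ over $t_p>p/2k$ is $O(\delta)$. Hence the variation of $m$ outside
$(0,1/2]^k$ is $O(\delta)$. Therefore replacing $c$ by zero changes $\Theta(\delta e)$ by $O(\delta)$.

For $c=0$ integrate over $t_k$ first. The function $\Psi^{(k)}$ vanishes at $0,t_1,\dots,t_{k-1}$, so the
result is zero unless $\sigma_k=k$. If $\sigma_k=k$, the result is
$\prod_{p<k}(1-t_p)^{\delta b_{pk}}$, and we obtain an entry of $\Theta$ for $k-1$ variables. Induction gives
$\Theta(\delta e)\to1$.

The zero divisor of $\det\Xi$ thus lies in the polar set of $\Theta$. It is a union of intersections of
hyperplanes with the convex set $\Omega$. Hyperplanes through the origin do not occur, since
$\Xi(0)=1$. This proves the second claim.\epf

\subsection{Two bilinear forms}

Put
$$
m_p(\sigma,\tau)=a_p+\sum_{p'<_\sigma p,\ p'<_\tau p}b_{pp'}\,,
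$$
and define symmetric bilinear forms on $V$ by
$$
S(\sigma,\tau)=\prod_pm_p(\sigma,\tau)\,,\qquad
\widehat S(\sigma,\tau)=\prod_p\frac{\sin\pi m_p(\sigma,\tau)}\pi\,.
$$
We have
\begin{equation}\label{A}
A_\sigma=\sum_\tau S(\sigma,\tau)\,\phi_\tau\,,\qquad \sum_\tau\phi_\tau=\frac1{t_1\cdots t_k}\,.
\end{equation}
Indeed, put $t_0=0$ and take a tree on $\{0,\dots,k\}$ rooted at $0$, with parent map $p\mapsto\bar p$. Then
$\prod_p(t_p-t_{\bar p})^{-1}$ is the sum of $\phi_\tau$ over the orderings in which each vertex follows its
parent. To see this, add the leaves one at a time; each sum over the positions of the new leaf
telescopes. Expanding $A_\sigma$ over trees gives (\ref{A}).

\begin{proposition}\label{forms}
Let $\widetilde\Theta$ be the matrix $\Theta$ for the exponents $(-a,\tilde c,-b)$, where
$\tilde c_p=a_p+c_p+\sum_{p'\neq p}b_{pp'}$. Then
$$
S(\tau,\Xi\sigma)=\widehat S(\widetilde\Theta\tau,\sigma)\,.
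$$
\end{proposition}

\pf It is enough to take $-a,-b$ large and positive, and $c$ much larger. Bend the lines of $\LL_\sigma$
to the left, into nested contours around $(-\infty,0]$, and collapse them onto this ray. Consider the
region
$$
\DD^-_{\sigma'}=\{0>t_{\sigma'_1}>\dots>t_{\sigma'_k}\}\,.
$$
The factor $t_p-t_{p'}$ with $p'<_\sigma p$ is negative there exactly when $p'<_{\sigma'}p$. Its argument is
then $\pm\pi$, according to the side of the ray on which $t_p$ lies. So the two sides for $t_p$ contribute
$2\ii\sin\pi m_p(\sigma,\sigma')$, and
\begin{equation}\label{fold}
\frac1{(2\pi\ii)^k}\int_{\LL_\sigma}\Psi_\sigma^{-1}\psi\,dt
=\sum_{\sigma'}\widehat S(\sigma,\sigma')\int_{\DD^-_{\sigma'}}|\Psi|^{-1}\psi\,dt
\end{equation}
for $\psi=\psi_{\tau'}$. Here $|\Psi|$ is obtained by replacing each linear factor by its absolute value.

The substitution $t_p=z_p/(z_p-1)$ takes $\DD^-_{\sigma'}$ to $\DD_{\sigma'}$. It takes $|\Psi|^{-1}$ to
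$\Psi_{\sigma'}$ with exponents $(-a,\tilde c,-b)$, and the density $\psi_{\tau'}dt$ to $(-1)^k\phi_{\tau'}dz$.
Multiply (\ref{fold}) by $S(\tau,\tau')$ and sum over $\tau'$. The form $(-1)^kS$ is the form $S$ for the
exponents $-a,-b$, so (\ref{A}) gives the statement.\epf

\subsection{The integrand without poles}

Define vectors in $V$ by
$$
H=\sum_\sigma\Big(\int_{\DD_\sigma}\Psi_\sigma\,dt\Big)\sigma\,,\qquad
B=\sum_\sigma\Big(\prod_{j=1}^k\frac1{a(\{\sigma_1,\dots,\sigma_j\})}\Big)\sigma\,.
$$
The vector $H$ is holomorphic near $e=0$.

\begin{lemma}\label{H}
\begin{itemize}
\item[(i)] The coordinates of $\Xi H$ lie in $\Q(e)$ and are regular at $e=0$.
\item[(ii)] We have $S(B,\tau)=1$ for every $\tau$. Moreover $H(a,c,b)$ is the value of $\Theta B$ at
$(a+1,c,b)$, where $1$ is added to every $a_p$.
\end{itemize}
\end{lemma}

\pf The top twisted algebraic de Rham cohomology of $X$ over the field $\Q(e)$ has dimension $k!$. Since
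$\Theta$ is generically invertible, the forms $A_\tau dt$ are a basis. Expand $dt$ in this basis and
integrate over the chambers, taking the exponents large. We get $H=\Theta\xi$, where $\xi$ has coordinates in
$\Q(e)$. The vector $\xi=\Xi H$ is holomorphic at zero, which proves (i).

For (ii) we show that $\sum_\sigma B_\sigma A_\sigma=(t_1\cdots t_k)^{-1}$, where $B_\sigma$ are the coordinates of $B$.
Group the terms by $p=\sigma_k$ and use induction. The sum becomes
$$
\frac1{t_1\cdots t_k\;a(\{1,\dots,k\})}\sum_p\Big(a_p+\sum_{p'\neq p}\frac{b_{pp'}t_p}{t_p-t_{p'}}\Big)
=\frac1{t_1\cdots t_k}\,.
$$
The second claim of (ii) is immediate. The first follows from (\ref{A}), because the $\phi_\tau$ are
linearly independent.\epf

\section{Resonant exponents and Verma modules}\label{res}

\subsection{Serre relations}

Let $\la,\mu$ be arbitrary. Give each index $p$ a color $i(p)$, with $k_i$ indices of color $i$, and put
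\begin{equation}\label{exp}
a_p=-s(\la,\al_{i(p)})\,,\quad c_p=-s(\mu,\al_{i(p)})\,,\quad b_{pp'}=s(\al_{i(p)},\al_{i(p')})\,.
\end{equation}
The space $F_\beta$ is the space of coinvariants in $V$ of the group of color-preserving permutations.
The operators $\Xi,\Theta,\widetilde\Theta$ descend to $F_\beta$, and $\Xi$ becomes the map of the
Introduction. We write $\Xi_{\la,\mu}$ to show the weights. The forms $S,\widehat S$ descend too, by
summation over the group in one argument. Propositions \ref{inv} and \ref{forms} remain true on $F_\beta$.

From now on, unless stated otherwise, $s$ is small and positive and $q$ is transcendental. The symbol
$\doteq$ means equality up to a factor from $\Q(q)^\times$ which is the same function for all such $s$
and all values of the free coordinates. Let $\Omega_s$ be the convex set of pairs $(\la,\mu)$ for which
(\ref{exp}) lies in $\Omega$.

Let a word $u$ stand for the vector $f_{u_k}\cdots f_{u_1}v_\la$. Commuting the raising operators through
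this product shows that $S$ and $\widehat S$ are, up to nonzero constants, the contravariant forms of the
classical and quantum Verma modules of highest weight $\la$. In particular they descend to $U_\beta$ and
$(U_q)_\beta$. These spaces have dimension $P(\beta)$. By the formulas of Shapovalov
\cite[Ch.~5]{Hu} and De Concini--Kac \cite[Prop.~1.9]{DK}, up to nonzero factors independent of $\la$,
\begin{equation}\label{Shap}
\begin{aligned}
\det S|_{U_\beta}&=\prod_{\al\in\Delta}\prod_{j\geq1}x_{\al,j}(\la)^{P(\beta-j\al)}\,,\\
\det\widehat S|_{(U_q)_\beta}&=\prod_{\al\in\Delta}\prod_{j\geq1}\big(\sin\pi sx_{\al,j}(\la)\big)^{P(\beta-j\al)}\,.
\end{aligned}
\end{equation}
So for generic $\la$ the radicals of $S,\widehat S$ in $F_\beta$ are the weight components of $K_1,K_q$.
Near the origin $\Xi$ and $\widetilde\Theta$ are invertible, and Proposition \ref{forms} gives
\begin{equation}\label{Serre}
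\Xi K_q\subset K_1\,,\qquad\widetilde\Theta K_1\subset K_q\,.
\end{equation}
By analytic continuation in $\la,\mu$, this holds wherever the operators are holomorphic.

For each $\beta$ fix words which form a basis of $U_\beta$. They also form a basis of $(U_q)_\beta$. Define
$$
Z_\beta(\la,\mu)=1/\det\big(\Xi_{\la,\mu}:(U_q)_\beta\to U_\beta\big)\,,\qquad Z_0=1\,.
$$
The substitution $t_p\mapsto1-t_p$ shows that reversal of words intertwines $\Xi_{\la,\mu}$ and
$\Xi_{\mu,\la}$. Reversal preserves $K_q$ and $K_1$. Hence $Z_\beta(\la,\mu)/Z_\beta(\mu,\la)$ is
independent of $\la,\mu$, and taking $\la=\mu$ shows that $Z_\beta$ is symmetric.

\subsection{Dependence on the highest weights}

Put
$$
\mathcal G(\la)=\prod_{\al\in\Delta}\prod_{j\geq1}G\big(x_{\al,j}(\la)\big)^{P(\beta-j\al)}\,.
$$

\begin{proposition}\label{dep}
The function $\mathcal G(\la)\,\mathcal G(\mu)/Z_\beta(\la,\mu)$ on $\Omega_s$ depends only on $\la+\mu$.
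\end{proposition}

\pf Call this function $h$. We first show that it has neither zeros nor poles.

The function $1/Z_\beta$ is holomorphic. By Proposition \ref{inv}, its zeros lie on the hyperplanes
$a(E)=-n$ and $c(E)=-n$, $n\in\Z_{>0}$, since $b(E)$ is small. If the colors in $E$ add up to $\gamma$, then
$$
a(E)=-s\big((\la+\rho,\gamma)-(\gamma,\gamma)/2\big)\,.
$$
For $\gamma=j\al$ this is $-jsx_{\al,j}(\la)$. So the poles of $\mathcal G(\la)\mathcal G(\mu)$ lie on the same
hyperplanes. By symmetry it suffices to find the order of $h$ along $a(E)=-n$. We compute it at a
generic point of this hyperplane at which all $\re c_p$ are large.

Each of the functions $a(E')$, and each $-sx_{\al,j}(\la)$ with $P(\beta-j\al)>0$, is either nonconstant on
the hyperplane or constant on it. In the second case its value is a negative rational number plus
$O(s)$. The rational number is bounded away from zero in terms of $\beta$, so the value is negative.

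This has two consequences at our point. First, no $-a(E')$ is a negative integer, so
$(-a,\tilde c,-b)\in\Omega^\circ$. By Proposition \ref{inv} and (\ref{Serre}), the map
$\widetilde\Theta:U_\beta\to(U_q)_\beta$ is holomorphic and invertible there. Second, the factors
$\Gamma(1+sx_{\al,j}(\la))$ are finite and nonzero.

Now Proposition \ref{forms} shows that $1/Z_\beta$ has the same order as $\det\widehat S/\det S$. By
(\ref{Shap}) and the identity
\begin{equation}\label{refl}
G(x)\,G(-x)=\pi sx/\sin\pi sx\,,
\end{equation}
this is the order of $1/\mathcal G(\la)$. Thus $h$ is holomorphic and nowhere zero.

Restrict $h$ to a generic line $(\la,\mu)=(\eta+x\xi,\,\eta-x\xi)$ in $\Omega_s$. By Lemma \ref{conv} it
is a quotient of entire functions of order at most one. Being entire and without zeros, it equals
$e^{C_0+C_1x}$ by Hadamard's theorem. It is even in $x$, so $C_1=0$.\epf

\subsection{Singular vectors}

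\begin{proposition}\label{sing}
Let $n=\la_i+1$ be a positive integer. For small $s$ and every word $u$,
$$
\Xi_{\la,\mu}(f_i^n\,u)=\theta^{-1}f_i^n\;\Xi_{\la-n\al_i,\,\mu}(u)\,,\qquad
\theta\doteq\frac{G(d_i)^n}{G(nd_i)}\,,
$$
where $\theta$ depends only on $n$ and $sd_i$. The symmetric statement holds for $\mu$ and right
multiplication.
\end{proposition}

\pf Put $\gamma=sd_i>0$. Fix $t_{n+1},\dots,t_k$ on their lines and integrate over $t_1,\dots,t_n$. The
weight function is symmetric in these $n$ variables and has simple poles, so it has no poles on the
diagonals between them. The integrand is therefore
$$
\prod_{p\leq n}t_p^{-a-1}\prod_{p<p'\leq n}(t_{p'}-t_p)^{-2\gamma}\;h(t_1,\dots,t_n)\,,\qquad a=-(n-1)\gamma\,.
$$
Here $h$ is symmetric, and is holomorphic when $t_1,\dots,t_n$ lie to the left of $1$ and of the remaining
lines. Letting $t_1,\dots,t_n$ tend to zero in turn, we see that $h(0)$ is $f_i^n$ times the integrand of
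$\Xi_{\la-n\al_i,\mu}(u)$.

Replace $a$ by $a-\delta$ with small $\delta>0$, and apply (\ref{fold}) to these $n$ variables. The formula
holds here as well: insert $\prod_p(1-t_p)^{-C}$ and continue analytically from large $C$, $-a$,
$-\gamma$. By the symmetry of $h$, all $n!$ integrals on the right side are equal. The sum of their
coefficients is
$$
\prod_{j=0}^{n-1}\sum_{l=0}^j\frac{\sin\pi(a-\delta+2l\gamma)}\pi
=\prod_{j=0}^{n-1}\frac{\sin\pi(a-\delta+j\gamma)\,\sin\pi(j+1)\gamma}{\pi\sin\pi\gamma}\,,
$$
and this vanishes at $\delta=0$.

When $j$ of the variables tend to zero, the integrand has logarithmic order $j((n-j)\gamma+\delta)$. At
$\delta=0$ this is positive for $0<j<n$ and zero for $j=n$. There is no divergence on the diagonals or at
infinity, as $s$ is small. Separating the radial variable shows that each integral equals
$C'h(0)/\delta+O(1)$, with $C'$ independent of $h$. Let $\delta\to0$. The inner integral becomes a constant
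times $h(0)$, and the constant depends only on $n,\gamma$. This proves the identity.

To find the constant take $u$ empty, so that $\theta$ is the scalar by which $\Theta$ acts on $f_i^n$. With
one color and arbitrary $a$, (\ref{A}) gives
$\sum_\sigma A_\sigma=n!\prod_{j=0}^{n-1}(a+j\gamma)/(t_1\cdots t_n)$. By Selberg's formula \cite{Se}, the scalar is
$$
\prod_{j=0}^{n-1}\frac{\Gamma(1+a+j\gamma)\,\Gamma(1+c+j\gamma)\,\Gamma(1+(j+1)\gamma)}
{\Gamma(1+a+c+(n+j-1)\gamma)\,\Gamma(1+\gamma)}\,.
$$
Put $a=-(n-1)\gamma$ and use (\ref{refl}). We get
$$
\theta=\frac{G(d_i)^n}{G(nd_i)}\prod_{j=1}^n\frac{j\sin\pi\gamma}{\sin\pi j\gamma}\,.
$$
The statement for $\mu$ follows by reversal.\epf

\section{The determinant formula}\label{BGG}

We work in the generality of Sec.~\ref{gen}. By (\ref{Serre}) and Proposition \ref{sing}, $\Xi$ maps the
relations of $M_q$ into those of $M$. By continuity this is so for all complex $s$ near zero. The induced
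map $M_q\to M$ is onto. Words which form a basis of $M$ span $M_q$ for $q$ near $1$. Hence they form a basis
of $M_q$, and the map is an isomorphism. Let $Z$ be the reciprocal of its determinant. We must show that
$Z\doteq\Pi$.

\subsection{The resolution}

Let $w=s_{i_l}\cdots s_{i_1}$ be a reduced expression in $W_I$. Put
$f_w=f_{i_1}^{n_1}\cdots f_{i_l}^{n_l}$, where $n_p$ is the $i_p$-th coordinate of
$s_{i_{p-1}}\cdots s_{i_1}(\la+\rho)$. For $w'\in W_J$ define $f'_{w'}$ in the same way from $\mu$, with the
factors in reverse order. Write
$$
\beta(w,w')=w\cdot\la+w'\cdot\mu-\nu\,,\qquad \chi\Big(\sum_il_i\al_i\Big)=\prod_iG(d_i)^{l_i}\,.
$$
Repeated use of Proposition \ref{sing} gives
\begin{equation}\label{two}
\Xi_{\la,\mu}(f_w\,u\,f'_{w'})=(\theta_w\theta'_{w'})^{-1}f_w\;\Xi_{w\cdot\la,\,w'\cdot\mu}(u)\;f'_{w'}\,.
\end{equation}
The numbers $n_pd_{i_p}$ are the positive numbers among $-(w(\la+\rho),\al)$, $\al\in\Delta_I$. Hence
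\begin{equation}\label{theta}
\theta_w\doteq\chi(\la-w\cdot\la)\prod_{\al\in\Delta_I,\ (w(\la+\rho),\al)<0}G\big(-(w(\la+\rho),\al)\big)^{-1}\,,
\end{equation}
and similarly for $\theta'_{w'}$.

\begin{proposition}\label{alt}
We have $\dim M=N(\la,\mu,\nu)$ and
\begin{equation}\label{prod}
Z\doteq\prod_{w\in W_I,\ w'\in W_J}
\Big[(\theta_w\theta'_{w'})^{P(\beta(w,w'))}\,Z_{\beta(w,w')}(w\cdot\la,w'\cdot\mu)\Big]^{\epsilon(ww')}\,.
\end{equation}
Terms with $P(\beta(w,w'))=0$ are omitted.
\end{proposition}

\pf First let $I=J=\{1,\dots,r\}$. The Bernstein--Gelfand--Gelfand resolution \cite[Ch.~6]{Hu} of the
right module $U/\sum_if_i^{\la_i+1}U$ has terms $\bigoplus_{\ell(w)=p}f_wU$. Its differentials are sums of
inclusions with signs. There is a similar resolution of $L_\mu$ by the left modules $Uf'_{w'}$. Tensor the
two over $U$ and take the component of weight $\beta$. As $U$ has no zero divisors, we obtain a complex with
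terms
$$
\bigoplus_{\ell(w)+\ell(w')=p}f_w\,U_{\beta(w,w')}\,f'_{w'}\,,
$$
whose differentials are again sums of inclusions with signs. Its homology is the component of weight $\nu$
of $H_\bullet(\n_-,L_\la\otimes L_\mu)$. By Kostant's theorem \cite{Ko}, the weights of $H_p(\n_-,L_{\nu'})$ are
$w\cdot\nu'$ with $\ell(w)=p$. These are not dominant for $p>0$. So the complex is a resolution of $M$.

For general $I,J$ replace the free coordinates by large positive integers. Then all three weights become
dominant, and $M$ does not change. Only $w\in W_I$ and $w'\in W_J$ contribute in weight $\beta$. So we again
have a resolution of $M$, and it is independent of the free coordinates. Its Euler characteristic is
$N(\la,\mu,\nu)$.

By (\ref{two}), the isomorphism $\Xi:(U_q)_\beta\to U_\beta$ maps $f_w(U_q)_{\beta(w,w')}f'_{w'}$ onto the
corresponding classical subspace. Both have dimension $P(\beta(w,w'))$. So the quantum subspaces satisfy the
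same inclusions. With the same signs they form a resolution of $M_q$, which $\Xi$ maps isomorphically onto
the classical one.

Use in each term the basis $f_wuf'_{w'}$, where $u$ runs over the chosen words. The differentials and the
augmentations then have entries in $\Q(q)$ and $\Q$ respectively. So, up to a factor in $\Q(q)^\times$, the
determinant on homology is the alternating product of the determinants on the terms. These are given by
(\ref{two}).\epf

\subsection{A combinatorial identity}

Denote by $\Pi_\beta(\la,\mu)$ the product $\Pi$ for $I=J=\emptyset$. Explicitly,
$$
\Pi_\beta(\la,\mu)=\chi(\beta)^{P(\beta)}\prod_{\al\in\Delta}\prod_{j\geq1}
\bigg(\frac{G(x_{\al,j}(\la))\,G(x_{\al,j}(\mu))}{G(jd_\al)\,G(x_{\al,-j}(\nu))}\bigg)^{P(\beta-j\al)}\,.
$$

\begin{lemma}\label{comb}
Formula (\ref{prod}) holds with $\Pi$ in place of $Z$ and $\Pi_{\beta(w,w')}$ in place of $Z_{\beta(w,w')}$.
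\end{lemma}

\pf All terms have the same $\nu$. The values of $\chi$, including those in (\ref{theta}), multiply to
$\chi(\beta)^{N(\la,\mu,\nu)}$. The denominators of the products $\Pi_{\beta(w,w')}$ give
$$
\prod_{\al,j}\big(G(jd_\al)\,G(x_{\al,-j}(\nu))\big)^{-N(\la,\mu,\nu+j\al)}\,.
$$

Consider next the remaining factors which involve $\la$. Put $\Lambda=\la+\rho$ and
$$
p(\xi)=\sum_{w'\in W_J}\epsilon(w')\,P(\xi-\rho+w'\cdot\mu-\nu)\,.
$$
The factors in question are $G((w\Lambda,\al)-jd_\al)^{\epsilon(w)p(w\Lambda-j\al)}$ for $\al\in\Delta$, $j\geq1$, and
$G(-(w\Lambda,\al))^{-\epsilon(w)p(w\Lambda)}$ for $\al\in\Delta_I$, $(w\Lambda,\al)<0$.

The group $W_I$ permutes $\Delta\setminus\Delta_I$. Replacing $\al$ by $w\al$, we see that these roots
contribute $\prod_{\al,j}G(x_{\al,j}(\la))^{N(\la-j\al,\mu,\nu)}$.

Let $\al\in\Delta_I$ and $d=d_\al$. Divide the contribution of $\al$ by
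\begin{equation}\label{extra}
\prod_{j\geq1}G(jd)^{N(\la,\mu,\nu+j\al)}=\prod_{w\in W_I}\prod_{j\geq1}G(jd)^{\epsilon(w)p(w\Lambda-j\al)}\,.
\end{equation}
Group $w$ with $s_\al w$, choosing $w$ so that $n=(w\Lambda,\al)/d>0$. Then $s_\al w\Lambda=w\Lambda-n\al$. The
exponent $\epsilon(w)p(w\Lambda-j\al)$ is carried by
$$
\frac{G((n-j)d)}{G(jd)}\ \ \text{if } j<n,\qquad 1\ \ \text{if } j=n,\qquad
\frac{G((n-j)d)\,G((j-n)d)}{G(jd)\,G(-jd)}\ \ \text{if } j>n\,.
$$
For $j=n$ the factor from (\ref{theta}) cancels $G(nd)^{-1}$. For $j>n$ the expression is $\doteq1$ by
(\ref{refl}). In the denominators with $j<n$ replace $j$ by $n-j$, and note that
$w\Lambda-(n-j)\al=s_\al(w\Lambda-j\al)$. Put $\al'=w^{-1}\al\in\Delta_I$. We are left with the factors
$G(x_{\al',j}(\la))$, $0<j<n$, raised to the powers
$$
\epsilon(w)\,p\big(w(\Lambda-j\al')\big)+\epsilon(ws_{\al'})\,p\big(ws_{\al'}(\Lambda-j\al')\big)\,.
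$$
For fixed $\al'$, as $w$ runs over the elements with $w\al'>0$, the pairs $\{w,ws_{\al'}\}$ partition $W_I$. So
the total exponent is $N(\la-j\al',\mu,\nu)$.

Thus the factors involving $\la$ give the first primed product of $\Pi$, times (\ref{extra}) for each
$\al\in\Delta_I$. The same argument applies to $\mu$. The factors (\ref{extra}) account for the exponent
$\iota(\al)$.\epf

\subsection{Proof of Theorem \ref{T1} for all $I,J$}

We first show, by induction on the height of $\beta$, that
\begin{equation}\label{Verma}
Z_\beta(\la,\mu)\doteq\Pi_\beta(\la,\mu)\,.
\end{equation}
Let $\beta\neq0$. Take $I=\emptyset$, $J=\{1,\dots,r\}$ and $\mu=0$. Then $M=0$ and $Z=1$.

We claim that also $\Pi=1$. Here $\iota(\al)=1$, and $N(\la,0,\nu)=0$. The numbers $N(\la-j\al,0,\nu)$ and
$N(\la,0,\nu+j\al)$ both equal $1$ if $\beta=j\al$, and both vanish otherwise. For $\beta=j\al$ we have
$x_{\al,j}(\la)=x_{\al,-j}(\nu)$, so the two factors cancel. Finally, if $j\geq1$ and $x_{\al,j}(0)>0$, then
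$\rho-j\al$ is shorter than $\rho$. It is therefore not a regular weight, and $N(\la,-j\al,\nu)=0$. This proves
the claim.

Compare Proposition \ref{alt} with Lemma \ref{comb}. The terms with $w'\neq1$ agree by induction. Hence
$Z_\beta(\la,0)\doteq\Pi_\beta(\la,0)$ for $\la$ in an open set. By Proposition \ref{dep} the ratio
$Z_\beta/\Pi_\beta$ depends only on $\la+\mu$. Analytic continuation gives (\ref{Verma}).

For arbitrary $I,J$, Proposition \ref{alt}, Lemma \ref{comb} and (\ref{Verma}) give $\Pi/Z=R(q)$ with
$R\in\Q(q)^\times$. Both $Z$ and $\Pi$ are holomorphic near $s=0$ and equal $1$ there. So the identity holds
for all complex $s$ near zero, and $R(1)=1$.\epf

\section{Selberg integrals}

\subsection{Proof of Theorem \ref{T2} for all $I,J$}

Choose a word $u^0$ with $T(u^0)\neq0$. It is a basis of $M_q$ for $q$ near $1$. Let $T_q$ be the functional on
$M_q$ with $T_q(u^0)=R(q)T(u^0)$. Its values on words lie in $\Q(q)$ and specialize to those of $T$. By
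Theorem \ref{T1},
\begin{equation}\label{TT}
T\circ\Xi=T_q/\Pi\,,
\end{equation}
which is (\ref{S1}).

For the exponents (\ref{exp}), the image of $H$ in $F_\beta$ is $k_1!\cdots k_r!$ times the vector
$$
\bar H=\sum_u\Big(\int_\DD\Phi_u^s\,dt\Big)u\,.
$$
By (\ref{TT}) we have $T_q(\bar H)=\Pi\cdot T(\Xi\bar H)$. By Lemma \ref{H}(i), $\varrho(s)=T(\Xi\bar H)$ is a
rational function of $s$, regular at zero. It has rational coefficients if $\la,\mu$ are integral. Moreover
$$
\varrho(0)=\frac1{k!}\sum_uT(u)\,.
$$

It remains to see that this sum is not zero. The space $U_\beta^*$ has a basis with two properties. Its
elements take nonnegative values on words, and the annihilator of each subspace $f_i^nU$ or $Uf_i^n$ is spanned
by a part of the basis. The Mirkovi\'c--Vilonen basis is an example \cite{BKK}. The line $M^*$ is an
intersection of such annihilators, so $T$ is proportional to a basis element. Hence all nonzero $T(u)$ have the
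same sign. This completes the proof of Theorems \ref{T2} and \ref{T3}.\epf

\subsection{Proof of Theorem \ref{T4}}

Let $\rho^\vee$ be defined by $(\rho^\vee,\al)=\hgt\al$, and put $\la'=\la-\rho^\vee/s$. Passing from $\la$ to $\la'$
adds $1$ to every $a_p$ and turns $\Pi$ into $\Pi^+$. As $I=\emptyset$, identity (\ref{TT}) continues analytically
in $\la$ for fixed $s$, so it holds at $\la'$. Lemma \ref{H}(ii) now gives
\begin{equation}\label{last}
T_q(\bar H)=\Pi^+\,(-s)^{-k}\,T(Y(\la'))\,,
\end{equation}
where
$$
Y(\xi)=\sum_u\Big(\prod_{j=1}^k\frac1{(\xi+\rho,\gamma_j)-(\gamma_j,\gamma_j)/2}\Big)u\,,\qquad
\gamma_j=\al_{u_1}+\dots+\al_{u_j}\,.
$$
By the same lemma, the image of $Y(\xi)$ in $U_\beta$ is obtained by applying the inverse of the contravariant
form of weight $\xi$ to a fixed functional. It is a Whittaker vector; compare \cite{DKT}. We evaluate $T(Y(\xi))$ by
counting its poles, as in Kumar's criterion of rational smoothness \cite{Ku}.

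Let $\widetilde\mu$ be obtained from $\mu$ by replacing the free coordinates by large integers. Put
$L=L_{\widetilde\mu}$ and $\eta=\widetilde\mu-\beta$. Then $M=L[\eta]$, and $\mathcal R$ is the set of pairs $(\al,j)$
for which $\eta+j\al$ is a weight of $L$.

By (\ref{Shap}), the image of $Y$ can have poles only on the hyperplanes $x_{\al,j}(\xi)=0$. On such a hyperplane
the Verma module has a singular vector $y\in U_{j\al}$ \cite[Ch.~4]{Hu}. So the radical of the form contains
$yU_{\beta-j\al}$. The dimension of this subspace equals the order of vanishing of the determinant. At a generic point
of the hyperplane the radical therefore equals $yU_{\beta-j\al}$, and the inverse form has a simple pole whose residue
takes values in the radical. The image of the radical in $L[\eta]$ is $yL[\eta+j\al]$, which is zero unless
$(\al,j)\in\mathcal R$. Hence
$$
C(\xi)=T(Y(\xi))\prod_{(\al,j)\in\mathcal R}x_{\al,j}(\xi)
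$$
is a polynomial. Along a generic ray $Y=O(|\xi|^{-k})$, so $\deg C\leq|\mathcal R|-k$. The polynomial is not zero,
because for large dominant $\xi$ all nonzero terms of $T(Y(\xi))$ have the same sign. It remains to show that
$|\mathcal R|\leq k$.

A simple reflection $s_i$ permutes $\Delta\setminus\{\al_i\}$ and reverses $\al_i$-strings of weights. So replacing
$\eta$ by $s_i\eta$ increases both $|\mathcal R|$ and $k$ by $\eta_i$. We may thus assume that $\eta$ is dominant.
Consider Lusztig's polynomial
$$
m(z)=\sum_{w\in W}\epsilon(w)\,P_z(w\cdot\widetilde\mu-\eta)\,,\qquad
\sum_\gamma P_z(\gamma)e^\gamma=\prod_{\al\in\Delta}(1-ze^\al)^{-1}\,.
$$
It is monic of degree $k$, and its coefficients are nonnegative \cite{Ka}. Since $m(1)=\dim L[\eta]=1$, we have
$m(z)=z^k$. Differentiating the definition at $z=1$ gives
$$
k=m'(1)=\sum_{\al\in\Delta}\sum_{j\geq1}\dim L[\eta+j\al]\geq|\mathcal R|\,.
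$$

So $|\mathcal R|=k$, and $C$ is a nonzero rational constant. Substitute this into (\ref{last}) and use
$-sx_{\al,j}(\la')=\hgt\al-sx_{\al,j}(\la)$. This gives the formula of Theorem \ref{T4}.\epf

\end{document}
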